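\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PV}{\mathcal{PV}}
\newcommand{\Perv}{{\rm Perv}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Crit}{{\rm Crit}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\pH}{{}^p\mathcal{H}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Uniqueness of the Donaldson-Thomas sheaf]{Hyperbolic localization characterizes the Donaldson-Thomas sheaf}
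\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Donaldson-Thomas theory is determined by its localization formula. Suppose that a perverse sheaf is attached to every oriented d-critical locus, compatibly with smooth pullbacks, and that its hyperbolic localization along smooth fixed loci is locally constant. We show that it is a direct sum of generalized monodromy eigensheaves of the sheaf of Brav, Bussi, Dupont, Joyce and Szendr\H{o}i. Their sheaf is therefore the only perverse categorification of the Behrend function which satisfies the integral identity, and orientation data cannot be avoided. We also show that every motivic solution of the Kontsevich-Soibelman integral identity factors through the motivic vanishing cycle, and that the multiplicative solutions of the Joyce-Song identities are exactly the traces of the powers of the monodromy.
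\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Overview}

Moduli spaces of sheaves on a Calabi-Yau threefold are locally critical loci of functions, and each version of Donaldson-Thomas theory integrates a local invariant of these functions. The numerical theory uses the Behrend function \cite{Beh}, the motivic theory uses the motivic vanishing cycle \cite{KS08}, and the cohomological theory uses the perverse sheaf of vanishing cycles \cite{KS10,BBDJS}. In each case the wall-crossing formula comes from the behaviour of the local invariant under $\C^\ast$-actions. This behaviour is expressed respectively by the identities of Joyce and Song \cite{JS}, the integral identity of Kontsevich and Soibelman, and the hyperbolic localization formula of Descombes \cite{Des}.

One may ask whether other local invariants would do as well. The Euler characteristic of a perverse sheaf is far from determining it, and different sheaves have in fact been proposed, for instance in the definitions of Gopakumar-Vafa invariants of \cite{KL} and \cite{MT}. At the numerical level two solutions are in use, the Behrend function and the constant function \cite{Bri}. In this paper we answer the question at all three levels: the localization formula forces the use of vanishing cycles, and the only freedom left lies in the monodromy.

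\subsection*{The Donaldson-Thomas perverse sheaf}

Sheaves have coefficients in $\Q$. For $h$ smooth of relative dimension $e$ we write $h^\dagger=h^\ast[e]$. A complex is \emph{lisse} if its cohomology sheaves are locally constant. We use oriented d-critical algebraic spaces, quasi-separated and locally of finite type over $\C$, and their smooth morphisms, as in \cite{Joy,BBBJ,Des}.

\begin{definition}
A \emph{d-critical theory} $F$ consists of a perverse sheaf $F_X$ on each oriented d-critical space $X$, and of an isomorphism $h^\dagger F_X\simeq F_{X'}$ for each smooth morphism $h:X'\to X$ of oriented d-critical spaces, compatible with composition.
\end{definition}

This is the structure needed to extend $F$ to Artin stacks by descent. The Donaldson-Thomas sheaf $P$ is such a theory \cite{BBDJS,BBBJ}. Its monodromy $T$ agrees on a chart with the Milnor monodromy up to sign, and $T^2$ commutes with smooth pullbacks. Let $C_n$ be the $n$-th cyclotomic polynomial, and let $P^{(n)}$ be the summand of $P$ on which $C_n(T^2)$ is locally nilpotent. Then $P=\bigoplus_{n\geq1}P^{(n)}$, and this sum is locally finite.

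\subsection*{Hyperbolic localization}

A $\C^\ast$-action on $X$ has a fixed locus $X^0$ and attracting and repelling loci $X^\pm$, with maps $\eta^\pm:X^\pm\to X$ and $p^\pm:X^\pm\to X^0$. We write $\eta,p$ for $\eta^+,p^+$. If the action preserves the d-critical structure and the orientation, then by \cite[Theorem 4.2]{Des}
\begin{align}\label{hl}
p_!\eta^\ast P_X\simeq P_{X^0}[-\Ind].
\end{align}
Here $\Ind$ is the number of positive weights minus the number of negative weights on the tangent space.

We call an action \emph{elementary} if its weights on the Zariski tangent spaces at the fixed points lie in $\{-1,0,1\}$. These are the actions which occur in the integral identity.

\begin{definition}
A d-critical theory $F$ is \emph{localizing} if $p_!\eta^\ast F_X$ is lisse for every elementary action which preserves the d-critical structure and the orientation, and whose fixed locus is smooth.
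\end{definition}

Any theory satisfying \eqref{hl} for elementary actions is localizing, since a smooth d-critical locus is locally smooth over the point. The definition asks for much less than \eqref{hl}: it involves no isomorphism, no index and no singular fixed locus.

\subsection*{The main result}

\begin{theorem}\label{main}
Let $F$ be a localizing d-critical theory. There are unique integers $r_n\geq0$ such that, for every oriented d-critical space or Artin stack $X$,
\begin{align*}
F_X\simeq\bigoplus_{n\geq1}\big(P_X^{(n)}\big)^{\oplus r_n}.
\end{align*}
These isomorphisms can be chosen compatible with \'etale morphisms. Conversely, every such sum is a localizing theory.
\end{theorem}

\begin{corollary}\label{cor}
Let $F$ be a localizing d-critical theory.
\begin{enumerate}
\item If the pointwise Euler characteristic of $F$ is the Behrend function, then $F_X\simeq P_X$ for all $X$. It is enough to assume this on the fat points $\Crit(x^n)\subset\A^1$.
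\item If $F\neq0$ and $F_{X\times Y}\simeq F_X\boxtimes F_Y$ for all $X,Y$, then $F_X\simeq P_X$ for all $X$.
\item If $F$ comes from a theory on unoriented d-critical spaces, then $F=0$.
\end{enumerate}
\end{corollary}

The localization hypothesis is needed in (1). The associated graded of the weight filtration of $P$ is a d-critical theory with the same Euler characteristic as $P$. It is semisimple, whereas $P$ is not.

\subsection*{Motivic and numerical versions}

The axioms for motivic and numerical weights are given in Section \ref{secweights}.

\begin{theorem}[Theorem \ref{theomot}]
Every motivic weight satisfying the integral identity, with values in a module on which $\LL$ and $\LL-1$ are invertible, is the image of the motivic vanishing cycle under a unique linear map.
\end{theorem}

\begin{theorem}[Theorem \ref{theonum}]
The multiplicative weights satisfying the Joyce-Song identities are the functions $1-\Lambda(T^k)$, $k\in\hat\Z$, where $\Lambda(T^k)$ is the Lefschetz number of the $k$-th power of the Milnor monodromy.
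\end{theorem}

The value $k=0$ gives the Behrend function up to sign, and $k=1$ gives the constant function on the critical locus.

All these results concern rules defined on all d-critical loci, or on all functions. They say nothing about a weight defined only on the moduli spaces of one threefold. We do not classify lifts to mixed Hodge modules.

\subsection*{Sketch of the proof}

No morphism between $F$ and $P$ is given, so we have to construct one. We begin with monomials. There $F$ is described by a cube of $\Q[T^{\pm1}]$-modules, and the localization hypothesis implies that the cube is built from one module $M$, free over each cyclotomic completion of $\Q[T]$. A monomial such as $x^2y^3$ has no nontrivial elementary symmetry, and we deal with this by adding auxiliary variables.

Next we apply the hypothesis to the deformation to the normal cone of a centre $Z\subset f^{-1}(0)$. This gives a blow-up formula for $F$, whose correction term is a constant sheaf on $Z$ determined by $M$. Functorial resolution of singularities and Krull-Schmidt cancellation then identify $F$ on any finite diagram of charts, and a limit argument gives an isomorphism on all charts at once. Finally we adjust this isomorphism so that it commutes with stabilization, and glue.

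\subsection*{Relations to other works}

The earlier results go in the opposite direction: they show that vanishing cycles satisfy the identities. For sheaves see \cite{KS10,Ric,Des}, and \cite{KPS,Des25} for stacks. For motives see \cite{Le,NP,Bu}. Kiem and Li \cite{KL} show that a gluing of vanishing cycle sheaves by isomorphisms of geometric origin is unique up to a $\Z/2$-local system. Here the local model is part of the conclusion.

The closest axiomatic treatment is that of Davison and Meinhardt \cite{DM,Mei}. Following Bittner \cite{Bit}, they take a blow-up formula as an axiom and develop Donaldson-Thomas theory from it. We deduce the blow-up formula from the integral identity, and classify the solutions. Reduction to monomial models is also the basis of Ayoub's criterion for a given morphism of specialization systems to be invertible \cite{Ayo}.

The description of a blow-up as a variation of $\C^\ast$-quotients is classical \cite{Tha}, and our splitting argument is in the spirit of Atiyah and Bott. Section \ref{secweights} uses the dictionary of \cite{GLM} between $\hat\mu$-varieties and homogeneous varieties over $\C^\ast$. Its polyhedral part is inspired by Varchenko's formula and by \cite{HK}.

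\section{Classification on monomial charts}

\subsection{Theories on charts}

A \emph{chart} is a pair $(U,f)$, where $U$ is a smooth separated scheme of finite type and $f$ is a regular function which does not vanish identically on any component. A morphism of charts $h:(U',f')\to(U,f)$ is a smooth morphism with $f'=f\circ h$. A chart is \emph{monomial} if $f^{-1}(0)$ is supported on a simple normal crossings divisor.

\begin{definition}
A \emph{theory on charts} consists of a perverse sheaf $F_U=F_{U,f}$ on each chart, supported on $\Crit(f)\cap f^{-1}(0)$, and of isomorphisms $h^\dagger F_U\simeq F_{U'}$ compatible with composition. It is \emph{localizing} if $p_!\eta^\ast F_U$ is lisse for every elementary action on $U$ such that $f$ is invariant and $f|_{U^0}=0$. Morphisms of theories are required to commute with the pullback isomorphisms.
\end{definition}

If a group $G$ acts on a chart, then the action and the projection $G\times U\to U$ are morphisms of charts. Hence $F_U$ is $G$-equivariant.

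The sheaves $\PV_{U,f}=\phi_f\Q_U[\dim U]$ form a localizing theory by \cite[Proposition 3.3]{Des}, which is \eqref{hl} on a chart. Let $\mathcal{O}_n$ be the completion of $\Q[T]$ at $C_n$, a discrete valuation ring, and put $\hat R=\prod_{n\geq1}\mathcal{O}_n$. By the monodromy theorem $\hat R$ acts on $\PV$, with $T$ acting as the Milnor monodromy. Write $\PV=\bigoplus_n\PV^{(n)}$ for the resulting decomposition.

An $\hat R$-module is \emph{admissible} if it has the form $M=\prod_nM_n$, with $M_n$ free of finite rank $m_n$ over $\mathcal{O}_n$. It defines a localizing theory
\begin{align*}
\PV\otimes_{\hat R}M\simeq\bigoplus_n(\PV^{(n)})^{\oplus m_n}.
\end{align*}
In this section and the next, $F$ and $F'$ are localizing theories on charts.

\subsection{The monomial models}

Fix a countable set $\Omega$ with multiplicities $N_j\in\Z_{>0}$, $j\in\Omega$, such that each value occurs infinitely often. For $I\subset\Omega$ finite, consider the chart
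\begin{align*}
A_I=\C^\ast\times\A^I,\qquad f_I=u\prod_{j\in I}x_j^{N_j},
\end{align*}
and write $F_I$ for the value of $F$ on it. The torus $(\C^\ast)^I$ acts on this chart, the $j$-th factor by $(u,x_j)\mapsto(\lambda^{-N_j}u,\lambda x_j)$. Its orbits in $f_I^{-1}(0)$ are the coordinate strata. Hence $F_I$ belongs to the category $\mathcal{D}_I$ of bounded complexes constructible for the coordinate stratification. For $J\subset I$ there is a morphism of charts
\begin{align*}
r_{I,J}:A_J\times(\C^\ast)^{I\setminus J}\to A_J,\qquad(u,x)\mapsto\Big(u\prod_{i\in I\setminus J}x_i^{N_i},\,x_J\Big),
\end{align*}
whose source is open in $A_I$.

For $j\in I$ we have four functors $\mathcal{D}_I\to\mathcal{D}_{I\setminus j}$. These are the restriction $i_j^\ast$ to $x_j=0$, the pushforward $p_{j!}$ along $x_j$, and the t-exact nearby and vanishing cycles
\begin{align*}
\Psi_jK=K|_{x_j=1}[-1],\qquad\Phi_jK=p_{j!}(K|_{\Re(x_j)\geq0}).
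\end{align*}
Functors attached to different indices commute by base change. We write $\Phi_J$, $p_{J!}$, etc.\ for their composites over $j\in J$. There are the usual triangles
\begin{equation}\label{triangles}
\begin{gathered}
i_j^\ast K[-1]\to\Psi_jK\xrightarrow{c_j}\Phi_jK\to,\\
p_{j!}K\to\Phi_jK\xrightarrow{v_j}\Psi_jK\to,
\end{gathered}
\end{equation}
in which both $c_jv_j$ and $v_jc_j$ equal $T_j-1$, where $T_j$ is the monodromy in $x_j$. Let $T$ be the monodromy in $u$. Since $F_I$ is equivariant, $T_j=T^{N_j}$ on $F_I$. We put $\tau_j=T^{N_j}-1$.

Let $V_J$ be the fibre at $u=1$ of the local system $\Phi_JF_J[-1]$. The morphism $r_{I,J}$ gives $\Psi_{I\setminus J}F_I=F_J$. We thus obtain a cube of finite-dimensional $\Q[T^{\pm1}]$-modules: for $j\notin J$ there are maps
\begin{align*}
c_j:V_J\to V_{J\cup j},\qquad v_j:V_{J\cup j}\to V_J,
\end{align*}
whose two composites are $\tau_j$, and maps with different indices commute. By \cite{GGM}, morphisms $F_I\to F'_I$ correspond bijectively to morphisms of cubes $(V_J)_{J\subset I}\to(V'_J)_{J\subset I}$. The condition on supports gives
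\begin{align}\label{support}
V_\emptyset=0,\qquad V_{\{o\}}=0\ \text{ if }N_o=1.
\end{align}

\begin{lemma}\label{lemweights}
Let $J\neq\emptyset$, and let $a,b\notin J$ be distinct. Then
\begin{align*}
p_{a!}\,i_b^\ast\,\Phi_JF_{J\cup\{a,b\}}=0.
\end{align*}
\end{lemma}

Proof: Suppose that $S,S'\subset I\setminus J$ are disjoint and nonempty, with $\sum_SN_j=\sum_{S'}N_j$. Giving weight $1$ to $x_S$ and weight $-1$ to $x_{S'}$ defines an elementary action on the chart $A_I$, and $f_I$ vanishes on its fixed locus. So $p_{S!}i_{S'}^\ast F_I$ is lisse, and
\begin{align}\label{balanced}
p_{S!}\,i_{S'}^\ast\,\Phi_JF_I=0.
\end{align}

Put $g=\gcd(N_a,N_b)$. Let $E$ be a set of $(N_a+N_b)/g$ new indices of multiplicity $g$, and let $I=J\cup\{a,b\}\cup E$. The complex in the lemma is $\Psi_EK$, where $K=p_{a!}i_b^\ast\Phi_JF_I$. We prove by descending induction on $E'\cup E''$ that
\begin{align*}
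K(E',E''):=p_{E'!}\,i_{E''}^\ast K=0
\end{align*}
for all disjoint $E',E''\subset E$. The case $E'=E''=\emptyset$ gives the lemma.

If $E'\cup E''=E$, then $|E'|\geq N_b/g$ or $|E''|\geq N_a/g$. In the first case apply \eqref{balanced} with $S\subset E'$ and $S'=\{b\}$. In the second case apply it with $S=\{a\}$ and $S'\subset E''$.

For the induction step, note that $\tau_a$ and $\tau_b$ act nilpotently on $K$ by \eqref{triangles}. So does $T^g-1$, which lies in the ideal $(\tau_a,\tau_b)$. Let $K'=K(E',E'')$ and $e\in E\setminus(E'\cup E'')$. By induction $p_{e!}K'=i_e^\ast K'=0$, so $c_e$ and $v_e$ are isomorphisms for $K'$. Their composite $T^g-1$ is nilpotent, hence $\Psi_eK'=0$. Together with $i_e^\ast K'=0$ this gives $K'=0$. $\Box$\medskip

For $J\neq\emptyset$ put $\theta_J=\big(\prod_{j\in J}\tau_j\big)/(T-1)$. Define $M(F)=\varprojlim_JV_J$, the limit being taken along the maps $v_j$.

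\begin{proposition}\label{propmodule}
The module $M=M(F)$ is admissible, and $V_J=M/\theta_JM$ for $J\neq\emptyset$. The map $v_j$ is the projection, and $c_j$ is induced by multiplication by $\tau_j$.
\end{proposition}

Proof: Take perverse cohomology in \eqref{triangles}. Lemma \ref{lemweights} then says that, for $J\neq\emptyset$, the square
\begin{align}\label{square}
\begin{array}{ccc}
V_{J\cup a}&\xrightarrow{\ c_b\ }&V_{J\cup\{a,b\}}\\
{\scriptstyle v_a}\big\downarrow&&\big\downarrow{\scriptstyle v_a}\\
V_J&\xrightarrow{\ c_b\ }&V_{J\cup b}
\end{array}
\end{align}
induces isomorphisms between the kernels, and between the cokernels, of parallel arrows. We conclude by Lemma \ref{lemcube}. $\Box$\medskip

Put $W=M/(T-1)M$. Suppose that $N_a=N_b$. Then $i_b^\ast F_{\{a,b\}}$ is perverse, and its map $v_a$ is the projection $M/\tau_bM\to M/\theta_{\{b\}}M$. Multiplication by $\theta_{\{b\}}$ identifies $W$ with the kernel of this projection. Hence, functorially in $F$,
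\begin{align}\label{base}
p_{a!}\,i_b^\ast F_{\{a,b\}}\simeq W\otimes\Q_{\C^\ast}[1].
\end{align}

For $F=\PV$, the function $uxy$ gives $\dim W=1$, and $ux^n$ gives $\dim V_{\{j\}}=n-1$ when $N_j=n$. Thus $\sum_{j|n}m_j\varphi(j)=n$ for all $n$, and all the ranks $m_j$ equal $1$. Since $f_I$ has degree one in $u$, the Milnor monodromy on $A_I$ is the monodromy in $u$; we choose the directions accordingly. Therefore $M(\PV)\simeq\hat R$, and
\begin{align}\label{section}
M(\PV\otimes_{\hat R}M)\simeq M,
\end{align}
functorially in the admissible module $M$.

\subsection{General monomial charts}

\begin{proposition}\label{propmonomial}
Morphisms between the restrictions of $F$ and $F'$ to monomial charts correspond bijectively to $\hat R$-linear maps $M(F)\to M(F')$.
\end{proposition}

Proof: By Proposition \ref{propmodule}, linear maps correspond to morphisms of cubes. The fibres of $r_{I,J}$ are connected, so $r_{I,J}^\dagger$ is fully faithful on perverse sheaves. Linear maps therefore correspond to families $\alpha_I:F_I\to F'_I$ compatible with all the $r_{I,J}$.

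Such a family is also compatible with relabelling. Indeed, let $\sigma$ be a permutation of $\Omega$ with finite support which preserves multiplicities. Transporting $(\alpha_I)$ by $\sigma$ gives a second family. The two corresponding linear maps agree modulo $\theta_J$ for every $J$ disjoint from the support of $\sigma$. The submodules $\theta_JM(F')$ for such $J$ have zero intersection, so the two maps are equal.

Let $(U,f)$ be monomial. Label the components $E_j$ of $f^{-1}(0)$ by a set $I\subset\Omega$ with the same multiplicities. Let $\hat U\to U$ be the $(\C^\ast)^I$-torsor of trivializations of the line bundles $\mathcal{O}(E_j)$. On $\hat U$ we have canonical equations $x_j$ of the $E_j$, and a unit $u=f/\prod x_j^{N_j}$. They define an equivariant map $\kappa:\hat U\to A_I$, which is smooth on an invariant neighbourhood of $f^{-1}(0)$. As the torus is connected, $\kappa^\dagger\alpha_I$ descends to a unique morphism $\alpha_U:F_U\to F'_U$. This is the only possible extension of the family.

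Let $h:U'\to U$ be a morphism of monomial charts. If each $h^{-1}(E_j)$ is irreducible or empty, the maps $\kappa$ for $U'$ and $U$ are related by some $r_{I,J}$, so $h^\dagger\alpha_U=\alpha_{U'}$. This covers open immersions, and any $h$ has this property Zariski locally on $U'$. $\Box$

\section{Classification on critical charts}

\subsection{Deformation to the normal cone}\label{secdef}

Let $(U,f)$ be a chart of dimension $d$, and let $Z\subset f^{-1}(0)$ be a smooth closed subscheme of codimension $c$ in $U$, with ideal $\mathcal{I}$. Let $\pi:\tilde U\to U$ be the blow-up of $Z$. Consider
\begin{align*}
q:D={\rm Spec}_U\bigoplus_{n\in\Z}\mathcal{I}^nt^{-n}\longrightarrow U,
\end{align*}
where $\mathcal{I}^n=\mathcal{O}_U$ for $n\leq0$. Both $\tilde U$ and $D$ are charts for the pullback of $f$.

If $(y,z)$ are \'etale coordinates on $U$ with $Z=\{y=0\}$, then $D$ has coordinates $(t,x,z)$ with $y=tx$. Give weight $1$ to $t$ and weight $-1$ to $x$. This action is elementary, and $D^0=Z$. The attracting locus is $D^+=\{x=0\}=Z\times\A^1$, and the repelling locus $D^-=\{t=0\}$ is the normal bundle of $Z$. The maps
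\begin{align}\label{quotients}
D\setminus D^-\to U,\qquad D\setminus D^+\to\tilde U
\end{align}
are $\C^\ast$-torsors and morphisms of charts. Put $G^\pm=p^\pm_!(\eta^\pm)^\ast F_D$.

Below, \emph{natural} means functorial in $F$ and compatible with base change along morphisms of charts $U'\to U$.

\begin{lemma}\label{lemG}
There are natural isomorphisms
\begin{align*}
G^+\simeq W\otimes\Q_Z[d-1],\qquad G^-\simeq W\otimes\Q_Z[d+1-2c].
\end{align*}
\end{lemma}

Proof: Let $D_2$ be the chart obtained from $D$ by the base change $t=ab$. It has coordinates $(a,b,x,z)$. Giving opposite weights $\pm1$ to any two of $a,b,x$ defines an elementary action, whose fixed locus lies over $Z$.

First use the action on $(a,b)$, with $a$ attracting. The fixed locus is $D^-$, and the localization of $F_{D_2}$ is a lisse complex $H$ on $D^-$. Near a component of $D^-$ write $f\circ q=t^ng$, with $g|_{D^-}\neq0$. Then $g|_{D^-}$ is homogeneous of degree $n\geq1$ in $x$. By Euler's relation, $(g,t)$ is smooth near the dense open subset $\{g\neq0\}$ of $D^-$. There $(g,a,b)$ is a morphism of charts from $D_2$ to $(\C^\ast\times\A^2,ua^nb^n)$, and \eqref{base} gives $H\simeq W\otimes\Q[d]$. Since $H$ is lisse and $D^-$ is smooth, this isomorphism extends uniquely to $D^-$.

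Pushing forward to $Z$, we see that the compactly supported pushforward of $F_{D_2}|_{b=0}$ is $W\otimes\Q_Z[d-2c]$. The symmetry exchanging $a$ and $b$ gives the same result for $F_{D_2}|_{a=0}$.

Now use the action on $(a,x)$, with $a$ attracting. The fixed locus is $Z\times\A^1_b$. The attracting and repelling localizations $H^\pm$ are lisse, so they are canonically pulled back from $Z$. Since $\{b\neq0\}\simeq D\times\C^\ast$, they are the pullbacks of $G^\pm[1]$. By base change $H^+|_{b=0}=H|_Z$, which gives $G^+$. The compactly supported pushforward of $H^-$ to $Z$ is $G^-[-1]$. It is also that of $F_{D_2}|_{a=0}$, which gives $G^-$.

Every step is functorial in $F$ and commutes with smooth base change on $U$. $\Box$

\subsection{The blow-up formula}

\begin{proposition}\label{propblowup}
Assume $c\geq2$, and put $L=W\otimes\Q_Z[d-c]$. There is a natural isomorphism
\begin{align*}
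\pH^0(\pi_\ast F_{\tilde U})\simeq
\begin{cases}F_U\oplus L&\text{if $c$ is even,}\\ F_U&\text{if $c$ is odd.}\end{cases}
\end{align*}
\end{proposition}

Proof: The complex $F_D[-1]$ descends to $[D/\C^\ast]$. Let $B$ be its pushforward to $U$. It carries an action of $H^\ast(B\C^\ast)=\Q[\xi]$, where $\xi$ has degree $2$.

Braden's theorem \cite{Bra} identifies $p^\mp_\ast(\eta^\mp)^!F_D$ with $G^\pm$, compatibly with smooth base change. These complexes are shifted local systems by Lemma \ref{lemG}. Since $B\C^\ast$ is simply connected, their equivariant versions are canonically pulled back from $Z$. By \eqref{quotients}, the local cohomology triangles of $D^-$ and $D^+$ are therefore
\begin{align*}
L[c-2]\otimes\Q[\xi]&\to B\to F_U\to,\\
L[-c]\otimes\Q[\xi]&\to B\to\pi_\ast F_{\tilde U}\to.
\end{align*}
Write $B^i=\pH^i(B)$. As $c\geq2$, the second triangle gives $B^0\simeq\pH^0(\pi_\ast F_{\tilde U})$.

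Let $L^i$ be the perverse cohomology of the first term of the first triangle. For $i\geq0$, it equals $L$ if $i\equiv c$ modulo $2$ and vanishes otherwise, and $\xi:L^i\to L^{i+2}$ is an isomorphism. We have $L^i\simeq B^i$ for $i\geq2$, and an exact sequence
\begin{align*}
0\to L^0\to B^0\to F_U\to L^1\to B^1.
\end{align*}
For $i=0,1$, the map $\xi:B^i\to B^{i+2}\simeq L^{i+2}\simeq L^i$ is a retraction of $L^i\to B^i$. Hence $B^0\simeq F_U\oplus L^0$. $\Box$

\subsection{Reconstruction from the monomial charts}

We use functorial principalization \cite[Theorem 3.35]{Kol}, \cite{Tem}. It attaches to each chart a sequence of blow-ups, with smooth centres lying over $f^{-1}(0)$, which ends with a monomial chart. The sequence commutes with smooth surjections, and it commutes with all smooth morphisms once blow-ups with empty centre are deleted. We discard centres of codimension one, and blow up centres of different codimensions one after the other.

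A \emph{finite diagram} $\Delta$ is a finite set of charts together with a finite set of morphisms between them. Let $\Perv(\Delta)$ be the category of families of perverse sheaves on these charts, equipped with a pullback isomorphism for each of the morphisms. It is abelian with finite-dimensional Hom spaces, so the Krull-Schmidt theorem holds in it \cite{Ati}.

\begin{lemma}\label{lemfinite}
If $M(F)\simeq M(F')$, then $F\simeq F'$ in $\Perv(\Delta)$ for every finite diagram $\Delta$.
\end{lemma}

Proof: Apply principalization to the disjoint union $\mathcal{U}$ of the charts of $\Delta$. An arrow $h:U'\to U$ gives two smooth surjections $\mathcal{U}\sqcup U'\to\mathcal{U}$, equal on $U'$ to the inclusion and to $h$. Hence at each step the centre over $U'$ is the pullback of the centre over $U$. We obtain diagrams $\Delta=\Delta_0,\dots,\Delta_l$ of the same shape, related by Cartesian squares, with $\Delta_l$ monomial.

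By Proposition \ref{propmonomial}, $F\simeq F'$ on $\Delta_l$. Suppose that $F\simeq F'$ on $\Delta_{i+1}$. Applying $\pH^0\pi_\ast$ and Proposition \ref{propblowup}, we get $F\simeq F'$ or $F\oplus L\simeq F'\oplus L'$ in $\Perv(\Delta_i)$. In the second case $L\simeq L'$, because $W\simeq W'$, and we cancel this summand. $\Box$

\begin{theorem}\label{theocharts}
The functors $F\mapsto M(F)$ and $M\mapsto\PV\otimes_{\hat R}M$ are inverse equivalences between localizing theories on charts and admissible $\hat R$-modules. In particular ${\rm End}(\PV)=\hat R$.
\end{theorem}

Proof: By Proposition \ref{propblowup}, $F_U$ is a direct summand of $\pH^0(\pi_\ast F_{\tilde U})$, functorially in $F$. With principalization and Proposition \ref{propmonomial}, this shows that a morphism of theories $\alpha$ is zero if $M(\alpha)=0$, and is invertible if $M(\alpha)$ is invertible. In view of \eqref{section}, it remains to show that $F$ is isomorphic to $F'=\PV\otimes_{\hat R}M(F)$.

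The space $\Hom(F',F)$ is the directed inverse limit of the finite-dimensional spaces $\Hom_{\Perv(\Delta)}(F',F)$. In such a system, the image of the limit in a given term equals the image of some later term, by linear compactness. By Lemma \ref{lemfinite}, for any given chart there is therefore a morphism of theories $F'\to F$ which is invertible on that chart.

Apply this to $A_J$, where $J$ consists of two indices of multiplicities $1$ and $n$, so that $\theta_J=T^n-1$. We get a morphism $\alpha^n:F'\to F$ such that $M(\alpha^n)$ is invertible modulo $T^n-1$. Its component over $\mathcal{O}_n$ is then invertible. Let $e_n\in\hat R$ be the idempotent of $\mathcal{O}_n$, acting on $F'$. The sum $\alpha=\sum_n\alpha^n\circ e_n$ is finite on each chart, and $M(\alpha)$ is invertible. Hence $\alpha$ is an isomorphism. $\Box$

\section{Classification on a d-critical algebraic space}

\subsection{Orientations and stabilization}

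For a chart $(U,f)$, the components of $\Crit(f)$ supported in $f^{-1}(0)$ form a d-critical locus, oriented by $K_U$. A morphism of charts induces a smooth morphism of oriented d-critical loci. Hence a d-critical theory restricts to a theory on charts, and $P$ restricts to $\PV$. If $f$ is invariant and $f|_{U^0}=0$, the fixed locus of the critical locus is the smooth scheme $U^0$. So a localizing theory restricts to a localizing theory.

The \emph{stabilization} $(U\times\A^1,f+z^2)$ has the same d-critical locus as $(U,f)$, with an isomorphic orientation. We use two known facts.
\begin{itemize}
\item Any two critical charts at a point of $X$ become isomorphic over $X$, \'etale locally, after sufficiently many stabilizations \cite[Theorem 2.20, Proposition 2.23]{Joy}.
\item A smooth morphism of d-critical loci is locally induced by a smooth morphism of critical charts \cite[proof of Proposition 4.5]{BBBJ}.
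\end{itemize}
By stabilizing we can always avoid the function $0$. By the Thom-Sebastiani theorem, $\PV_{f+z^2}\simeq\PV_f$, with $T$ replaced by $-T$, and the reflection $z\mapsto-z$ acts on $\PV_{f+z^2}$ by $-1$.

Let $F$ be a localizing d-critical theory. By Theorem \ref{theocharts}, its restriction to charts is $\bigoplus_j(\PV^{(j)})^{\oplus m_j}$. Write $j^\ast$ for the order of $-\zeta$, where $\zeta$ is a root of unity of order $j$.

\begin{lemma}\label{lemsign}
The automorphism $-1$ of the orientation of $X$ acts on $F_X$ by $-1$. Moreover $m_j=m_{j^\ast}$ for all $j$.
\end{lemma}

Proof: The first claim is local. On a stabilized chart the automorphism is induced by $z\mapsto-z$, which acts by $-1$ on $\PV$, and hence on $F$.

On $(\C^\ast\times\A^1,ux^j)$ with $j\geq2$, the sheaf $F$ is a shifted local system on $\C^\ast$. Each primitive $j$-th root of unity is an eigenvalue of its monodromy with multiplicity $m_j$. Computed on the stabilization, this multiplicity is $m_{j^\ast}$. The case $j=1$ follows from the case $j=2$. $\Box$

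\subsection{Gluing the isomorphisms}

Proof of Theorem \ref{main}: The theories $P^{(n)}$ are localizing by \eqref{hl}. The restriction of $P^{(n)}$ to charts is the sum of the $\PV^{(j)}$ over $j\in\{2n,(2n)^\ast\}$, and these sets partition $\Z_{>0}$. We must therefore take $r_n=m_{2n}$. Put $F'=\bigoplus_n(P^{(n)})^{\oplus r_n}$. By Lemma \ref{lemsign}, the set $\mathcal{S}$ of isomorphisms $F'\to F$ of theories on charts is nonempty.

The sign $-1$ of an orientation acts in the same way on $F$ and on $F'$. So a local morphism $F'_X\to F_X$ can be transported from one orientation to another, independently of how the two are identified. In particular we can define $\Sigma:\mathcal{S}\to\mathcal{S}$ by
\begin{align*}
(\Sigma\alpha)_{U,f}=\alpha_{U\times\A^1,f+z^2}.
\end{align*}
The same formula defines $\Sigma$ on the endomorphisms of $F'$ on charts. By Theorem \ref{theocharts}, these form the product over $n$ of the rings of $r_n\times r_n$ matrices over the completion of $\Q[T]$ at $C_n(T^2)$. On this ring $\Sigma$ is the substitution $T\mapsto-T$, which is bijective. The set $\mathcal{S}$ is a torsor under the units of this ring, and $\Sigma(\alpha\gamma)=\Sigma(\alpha)\Sigma(\gamma)$. So $\Sigma$ is a bijection of $\mathcal{S}$. Choose $\alpha_d\in\mathcal{S}$, $d\in\Z$, with $\Sigma\alpha_{d+1}=\alpha_d$.

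Fix $e\in\Z$. On each critical chart of $X$ of dimension $d$, consider the isomorphism $\alpha_{d-e}$. These isomorphisms commute with \'etale morphisms of charts and with stabilization. They therefore glue to an isomorphism $\beta^e_X:F'_X\to F_X$. If $h:X'\to X$ is smooth of relative dimension $k$, its local description by charts gives
\begin{align*}
h^\dagger\beta_X^e=\beta_{X'}^{e+k}.
\end{align*}
For an algebraic space we take $\beta^0_X$. For a stack we take $\beta^e$ on each smooth atlas of relative dimension $e$, and the last formula shows that these descend. $\Box$\medskip

Proof of Corollary \ref{cor}: Put $\delta_n=\sum_{j|n}m_j\varphi(j)$. For $n\geq2$, the value of $F$ on $\Crit(x^n)$ has dimension $\delta_n-m_1$.

In case (1) this dimension is $n-1$. Hence $m_j=1$ for $j\geq2$, and $m_1=m_2=1$.

In case (2), the value of $F$ on the point has dimension $m_2=m_1$. So $m_1^2=m_1$, and $m_1=1$ because $F\neq0$. The Milnor monodromy of $x^n+y^n$ has the eigenvalue $1$ with multiplicity $n-1$, and each other $n$-th root of unity with multiplicity $n-2$. Thus $(\delta_n-1)^2=(n-2)\delta_n+1$. Since $\delta_n>0$, we get $\delta_n=n$, and all $m_j$ equal $1$.

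In case (3), the automorphism $-1$ of the orientation acts both by $1$ and, by Lemma \ref{lemsign}, by $-1$. $\Box$

\section{Motivic and numerical weights}\label{secweights}

In this section we allow all pairs $(U,f)$ with $U$ smooth, including those with $f=0$. For an action leaving $f$ invariant, we put $f^0=f|_{U^0}$, and $d^\pm$ denotes the rank of the affine bundle $U^\pm\to U^0$. Weights are written without the usual normalizing factor $\LL^{-\dim U/2}$ or $(-1)^{\dim U}$.

\subsection{The integral identity}

Let $A$ be a module over $\Z[\LL^{\pm1},(\LL-1)^{-1}]$. A \emph{motivic weight} is a family of $\Z[\LL]$-linear maps $w_{U,f}:K_0({\rm Var}/f^{-1}(0))\to A$. One should think of $w_{U,f}(Y)$ as the integral of the weight over $Y$. We require the following.
\begin{enumerate}
\item[(M1)] $w_{U',f'}(Y)=w_{U,f}(Y)$ for each smooth morphism of pairs $U'\to U$ and each $Y\to f'^{-1}(0)$.
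\item[(M2)] $w_{\A^1,x}=0$.
\item[(M3)] For each elementary action and each $Y\to(f^0)^{-1}(0)$, the integral identity holds:
\begin{align*}
w_{U,f}(Y\times_{U^0}U^+)=\LL^{d^+}w_{U^0,f^0}(Y).
\end{align*}
\end{enumerate}

Let $\mathcal{M}^{\hat\mu}$ be the Grothendieck ring of varieties with good $\hat\mu$-action, localized at $\LL$. Recall that in this ring a linear action on an affine space factor may be replaced by the trivial one. Choose a principalization of $f$, with open strata $E_J^\circ$ and multiplicities $N_j$. The integral over $Y$ of the motivic nearby cycle is \cite{DL}
\begin{align}\label{DLformula}
S_f(Y)=\sum_{J\neq\emptyset}(1-\LL)^{|J|-1}[Y\times_U\tilde E_J^\circ]\in\mathcal{M}^{\hat\mu}.
\end{align}
Here, if $f=u\prod_Jx_j^{N_j}$ locally and $g=\gcd_JN_j$, then $\tilde E_J^\circ$ is the $\mu_g$-cover $z^gu=1$ of $E_J^\circ$. For $f=0$ we put $S_f=0$. The integral of the motivic vanishing cycle is $[Y]-S_f(Y)$.

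\begin{theorem}\label{theomot}
For every motivic weight $w$ there is a unique $\Z[\LL^{\pm1}]$-linear map $\rho:\mathcal{M}^{\hat\mu}\to A$ such that $w_{U,f}(Y)=\rho([Y]-S_f(Y))$ for all $U,f,Y$.
\end{theorem}

Proof: Put $\psi_U(Y)=w_{{\rm pt},0}(Y)-w_{U,f}(Y)$. It vanishes when $f=0$. When $f^0=0$, (M3) says that $\psi_U(Y\times_{U^0}U^+)=0$.

\emph{Blow-ups.} Apply this to $D$ and $Y\to Z$, for the action of Section \ref{secdef} and for its inverse. By \eqref{quotients}, both $(\LL-1)\psi_U(Y)$ and $(\LL-1)\psi_{\tilde U}(Y\times_U\tilde U)$ equal $-\psi_D(Y)$. Hence $\psi_U(Y)=\psi_{\tilde U}(Y\times_U\tilde U)$ for all $Y$. After principalizing and stratifying $Y$, we are reduced to the value $\psi_J(Y,u)$ of $\psi$ on a map $(u,0):Y\to A_J$. We write $\psi_n$ for $\psi_{\{b\}}$ when $N_b=n$.

\emph{Two indices.} Let $a\neq b$ in $J$, and consider $Y\times\A^1_a\to A_J$, the other coordinates $x_j$ being zero. We claim that $\psi(Y\times\A^1_a)=0$. Take $g$ and $E$ as in Lemma \ref{lemweights}, and consider $Y\times\A^1_a\times(\C^\ast)^E\to A_{J\cup E}$.

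Since $g\in\Z N_a+\Z N_b$, the unit $\prod_Ex_e^g$ can be absorbed by rescaling $x_a$ and $x_b$. So the value of $\psi$ on this variety is $(\LL-1)^{|E|}\psi(Y\times\A^1_a)$. On the other hand, expand each factor $\C^\ast$ as $[\A^1]-[0]$. Each term vanishes, by the integral identity for the action used in \eqref{balanced}. This proves the claim, which reads
\begin{align}\label{remove}
\psi_J(Y,u)=-\psi_{J\setminus a}(Y\times\C^\ast,ux^{N_a}).
\end{align}

\emph{One index.} Torus invariance gives
\begin{align}\label{invariance}
\psi_n(Y\times\C^\ast,ux^n)=(\LL-1)\psi_n(Y,u).
\end{align}
Say that $(Y,u)$ is \emph{$n$-homogeneous} if $u$ has weight $n$ for some $\C^\ast$-action on $Y$. In that case $(Y\times\C^\ast,ux^n)\simeq(Y\times\C^\ast,u)$. Suppose that $(Y,u)$ is both $m$-homogeneous and $n$-homogeneous. Applying \eqref{remove} in the two possible ways to a pair of indices of multiplicities $m,n$, we get $\psi_m(Y,u)=\psi_n(Y,u)$.

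For a $\mu_n$-variety $S$, define
\begin{align*}
\rho([S])=(\LL-1)^{-1}\psi_n(S\times^{\mu_n}\C^\ast,x^n).
\end{align*}
By the previous paragraph this is unchanged when $n$ is replaced by a multiple. It is additive. It respects the relation on linear actions, because vector bundles are Zariski locally trivial. So $\rho$ is defined on $\mathcal{M}^{\hat\mu}$. By (M2), $\rho([Y])=w_{{\rm pt},0}(Y)$ when the action is trivial.

Now let $g=\gcd_JN_j$ and $b\in J$, and let $S\to Y$ be the cover $z^gu=1$. Then $(S\times^{\mu_g}\C^\ast,x^g)\simeq(Y\times\C^\ast,ux^g)$. By \eqref{remove}, \eqref{invariance} and a change of coordinates on the torus,
\begin{align*}
(\LL-1)\psi_J(Y,u)&=(-1)^{|J|-1}\psi_{N_b}\Big(Y\times(\C^\ast)^J,u\prod_Jx_j^{N_j}\Big)\\
&=(1-\LL)^{|J|-1}\psi_{N_b}(Y\times\C^\ast,ux^g)\\
&=(1-\LL)^{|J|-1}(\LL-1)\rho([S]).
\end{align*}
Comparing with \eqref{DLformula} gives $\psi=\rho\circ S_f$.

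Finally, for the function $ux^n$ and $Y=S\times^{\mu_n}\C^\ast$, one has $S_f(Y)=(\LL-1)[S]$. This gives the uniqueness of $\rho$. $\Box$

\subsection{The Joyce-Song identities}

A \emph{multiplicative weight} is a family of constructible functions $w_{U,f}:f^{-1}(0)\to\C$, compatible with smooth pullback, such that
\begin{align*}
w_{{\rm pt},0}=1,\qquad w_{\A^1,x}=0,\qquad w_{f\boxplus g}(x,y)=w_f(x)w_g(y)
\end{align*}
whenever $f(x)=g(y)=0$. For an elementary action and a fixed point $z\in f^{-1}(0)$, let $U_z^\pm$ be the fibres of $p^\pm$, and put $\PP_z^\pm=(U_z^\pm\setminus z)/\C^\ast$. The \emph{Joyce-Song identities}, in the local form of \cite[Theorem 5.11]{JS}, are
\begin{equation}\label{JSid}
\begin{gathered}
w_{U,f}(z)=w_{U^0,f^0}(z),\\
\int_{\PP_z^+}w\,d\chi-\int_{\PP_z^-}w\,d\chi=(d^+-d^-)\,w_{U,f}(z).
\end{gathered}
\end{equation}
The Lefschetz number $\Lambda(T^k)$ on a Milnor fibre is periodic in $k$, so it is defined for $k\in\hat\Z$.

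\begin{theorem}\label{theonum}
The multiplicative weights satisfying \eqref{JSid} are exactly the functions $w^{(k)}=1-\Lambda(T^k)$, $k\in\hat\Z$. Two of them coincide if and only if the values of $k$ are divisible by the same integers.
\end{theorem}

Proof: The function $w^{(k)}$ is the supertrace of $T^k$ on the stalks of $\phi=\phi_f\Q_U$. It is multiplicative by the Thom-Sebastiani theorem. By \cite[Proposition 3.3]{Des},
\begin{align*}
H_c^\ast(U_z^\pm,\phi)\simeq(\phi_{f^0}\Q_{U^0})_z[-2d^\pm],
\end{align*}
compatibly with the monodromy. The supertrace on $H_c^\ast(U_z^+\setminus z,\phi)$ vanishes by the Gysin sequence. This gives the first identity.

Applying the same result to the spaces $(U\times(\A^m\setminus0))/\C^\ast$, we see that $H^\ast_{c,\C^\ast}(U_z^\pm,\phi)$ is $(\phi_{f^0}\Q_{U^0})_z[-2d^\pm]\otimes\Q[\xi]$. Its supertrace in degrees at most a large integer $l$ is thus a constant depending on $l$, minus $d^\pm w^{(k)}(z)$. By the long exact sequence of $z\in U^\pm_z$, it is also the truncated supertrace on $H^\ast_{\C^\ast}(z,\phi)$, minus $\int_{\PP^\pm_z}w^{(k)}d\chi$. Subtracting the formulas for the two signs gives the second identity.

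Conversely, let $w$ be a solution and put $\psi=1-w$. For the action on $D$, \eqref{JSid} reads
\begin{align}\label{numblow}
\psi_U(z)=\int_{\pi^{-1}(z)}\psi_{\tilde U}\,d\chi.
\end{align}
So $\psi$ is determined by its values $a(N_1,\dots,N_r)$ at the origin for the monomials $x_1^{N_1}\cdots x_r^{N_r}$. By Lemma \ref{lemcones}, these vanish for $r\geq2$, and the numbers $\epsilon_n=a(n)/n$ satisfy $\epsilon_m\epsilon_n=\epsilon_{{\rm lcm}(m,n)}$. Also $\epsilon_1=1$.

Hence $\epsilon_n\in\{0,1\}$, and the set of $n$ with $\epsilon_n=1$ is stable under divisors and least common multiples. It is therefore the set of divisors of some $k\in\hat\Z$. For a principalization $\pi$ we obtain
\begin{align*}
\psi(z)=\sum_{N_j|k}N_j\,\chi(E_j^\circ\cap\pi^{-1}(z)),
\end{align*}
which is A'Campo's formula for $\Lambda(T^k)$ \cite{AC}. The last assertion follows from this formula and from the values on $x^n$. $\Box$

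\section{Technical lemmas}

\subsection{Cubes of modules}

\begin{lemma}\label{lemcube}
Let $(V_J,c_j,v_j)$ be a cube of finite-dimensional $\Q[T^{\pm1}]$-modules, indexed by the finite subsets of $\Omega$, with $c_jv_j=v_jc_j=\tau_j$. Assume \eqref{support}. Assume also that for $J\neq\emptyset$ the squares \eqref{square} induce isomorphisms on the kernels and cokernels of parallel arrows. Then $M=\varprojlim V_J$ satisfies the conclusions of Proposition \ref{propmodule}.
\end{lemma}

Proof: Let $J\neq\emptyset$ and $b\notin J$, and choose a further index $o$ with $N_o=1$. The kernels of $c_b$ on $V_J$, on $V_{J\cup o}$ and on $V_{\{o\}}=0$ are isomorphic. So all the maps $c_b$ are injective. In the same way all the maps $v_b$ are surjective, and hence $M\to V_J$ is surjective.

It follows that $c_bV_J=\tau_bV_{J\cup b}$. By the hypothesis on cokernels, the quotients $V_{J\cup b}/\tau_bV_{J\cup b}$ for $J\neq\emptyset$ are all identified by the maps $v$. Inverse limits of finite-dimensional spaces are exact, so we get exact sequences
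\begin{align}\label{exact}
0\to V_J\xrightarrow{c_b}V_{J\cup b}\to M/\tau_bM\to0\qquad(J\neq\emptyset).
\end{align}
If $x\in M$ has components $x_J$, then
\begin{align}\label{mult}
c_b(x_J)=c_bv_b(x_{J\cup b})=(\tau_bx)_{J\cup b}.
\end{align}
Since we can always choose $b\notin J$ with $N_b=n$, this shows that $T^n-1$ is injective on $M$ for every $n$.

The element $\prod_{j\in J}\tau_j$ kills $V_J$, because it factors through $V_\emptyset$. So $M=\prod_nM_n$, where $M_n$ is a separated $\mathcal{O}_n$-module. By \eqref{exact} with $N_b=n$, the quotient $M_n/C_nM_n$ is finite-dimensional. Hence $M_n$ is finitely generated, and it is free because it is torsion-free.

Suppose that $J$ contains an index $o$ with $N_o=1$. Then $\theta_J=\prod_{j\in J\setminus o}\tau_j$ kills $V_J$, because it factors through $V_{\{o\}}$. By \eqref{exact},
\begin{align*}
\dim V_J=\sum_{j\in J\setminus o}\dim M/\tau_jM=\dim M/\theta_JM.
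\end{align*}
Thus $V_J=M/\theta_JM$. For any other $J\neq\emptyset$, add such an index $o$. By \eqref{mult}, $x_J=0$ if and only if $(T-1)x$ lies in $\theta_{J\cup o}M=(T-1)\theta_JM$. This is equivalent to $x\in\theta_JM$. The description of $c_b$ is \eqref{mult}. $\Box$

\subsection{Numerical weights of monomials}

\begin{lemma}\label{lemcones}
For a multiplicative weight satisfying \eqref{JSid}, one has $a(N_1,\dots,N_r)=0$ for $r\geq2$, and $a(m)a(n)=\gcd(m,n)\,a({\rm lcm}(m,n))$.
\end{lemma}

Proof: \emph{A valuation on cones.} Set $a(N)=0$ if some entry of $N$ is zero. For $S\subset\{1,\dots,r\}$ with $|S|\geq2$ and $i\in S$, let $N^i$ be obtained from $N$ by replacing $N_i$ with $\sum_{j\in S}N_j$. We claim that
\begin{align}\label{star}
a(N)=\sum_{i\in S}a(N^i).
\end{align}
If all entries are positive, this is \eqref{numblow} for the centre $x_S=0$. Suppose that the only zero entry is $N_i$, with $i\in S$. Then the claim is $a(N^i)=0$. This follows from the first identity in \eqref{JSid}, with weight $1$ on $x_i$ and weight $-1$ on $x_{S\setminus i}$. In the remaining cases every term is zero.

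Let $\ell$ be a nonzero integral linear form on a lattice $\Gamma$ of rank $r$, and let $\sigma\subset\{\ell\geq0\}$ be a rational polyhedral cone. Define $a(\sigma,\ell)$ as the sum of the numbers $a(\ell(e_1),\dots,\ell(e_r))$ over the $r$-dimensional cones $\langle e_1,\dots,e_r\rangle$ of a unimodular subdivision of $\sigma$. Two such subdivisions are connected by smooth star subdivisions and their inverses \cite{Wlo}, so this is well defined by \eqref{star}. It is linear in the indicator function of $\sigma$, modulo lower-dimensional cones.

Say that $\sigma$ \emph{splits} if $\Gamma=\Gamma'\oplus\Z e$ and $\sigma=\sigma'\times\R_{\geq0}e$, with $\ell(e)=0$. Then $a(\sigma,\ell)=0$. In particular $a$ vanishes on cones containing a line.

\emph{A product formula.} Take two such cones $(\sigma',\ell_1)$ and $(\sigma'',\ell_2)$, of full dimensions $r$ and $s$. Let $\sigma_1,\sigma_2,\sigma_0$ be the parts of $\sigma'\times\sigma''$ where $\ell_1\leq\ell_2$, $\ell_1\geq\ell_2$ and $\ell_1=\ell_2$. We regard $\sigma_0$ as a cone in the lattice $\ker(\ell_1-\ell_2)$. Let $g$ be the divisibility of $\ell_1-\ell_2$, and let $t$ be the coordinate on $\R_{\geq0}$. Then
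\begin{align}\label{product}
a(\sigma',\ell_1)\,a(\sigma'',\ell_2)={}&g\,a(\sigma_0,\ell_1)-g\,a(\sigma_0\times\R_{\geq0},\ell_1+t)\nonumber\\
&-a(\sigma_1,\ell_1)-a(\sigma_2,\ell_2).
\end{align}
By additivity we may assume that $\sigma'$ and $\sigma''$ are orthants, with values $N$ and $N'$ on their generators. If an entry is zero, all the cones on the right split, and both sides vanish. Otherwise multiplicativity gives, for $f=x^N+y^{N'}$,
\begin{align*}
\psi_f(0)=a(N)+a(N')-a(N)a(N').
\end{align*}

We compute $\psi_f(0)$ in a second way. By finitely many star subdivisions of two-dimensional cones on which $\ell_1-\ell_2$ changes sign, one obtains a fan in which each cone lies in $\sigma_1$ or in $\sigma_2$ \cite{Gow}. Both monomials vanish on the centres, so \eqref{numblow} applies. The forms $\ell_1$ and $\ell_2$ are positive on every new ray. On a cone contained in $\sigma_1$, the pullback of $f$ is $z^{\ell_1}(1+z^{\ell_2-\ell_1})$, and similarly for $\sigma_2$. Only two kinds of torus orbits contribute to the Euler integral.

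The first kind corresponds to the maximal cones of $\sigma_0$. Such an orbit is a copy of $\C^\ast$, which the strict transform of $f^{-1}(0)$ meets transversally in $g$ points. These orbits contribute $g\,a(\sigma_0\times\R_{\geq0},\ell_1+t)-g\,a(\sigma_0,\ell_1)$.

The second kind consists of the fixed points. Those whose cone has $\min(\ell_1,\ell_2)>0$ on all its rays contribute $a(\sigma_1,\ell_1)+a(\sigma_2,\ell_2)$. Consider next the maximal cones whose rays with $\ell_1=0$ are exactly a given nonempty set $S$ of rays of $\sigma''$. Passing to the quotient by the span of $S$, we see that they contribute $a(N,0,\dots,0)$, with $s-|S|$ zeros. The sum over $S$ is $a(N)$. In the same way the rays of $\sigma'$ give $a(N')$. Comparing the two expressions for $\psi_f(0)$ proves \eqref{product}.

\emph{Vanishing in large rank.} Say that $(\sigma,\ell)$ has \emph{level} $n$ if $\sigma$ is pointed and generated by lattice vectors on which $\ell$ equals $0$ or $n$. We claim that then $a(\sigma,\ell)=0$ as soon as $r\geq n+2$.

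The polyhedron $\sigma\cap\{\ell=n\}$ has integral vertices. By Brion's theorem \cite[Chapter 6]{Bar}, its indicator function is the sum of those of its tangent cones at the vertices, modulo rational polyhedra containing lines. Subdivide these tangent cones unimodularly. We are reduced to $\sigma=\langle v,e_1,\dots,e_{r-1}\rangle$, where the $e_i$ form a basis of $\ker\ell$ and $v$ is a lattice vector with $\ell(v)=n$.

Complete this basis by $e_0$ with $\ell(e_0)>0$, and write $v=me_0+\sum b_ie_i$, so that $1\leq m\leq n$. Since $r-1>m$, two of the $b_i$, say $b_1$ and $b_2$, are congruent modulo $m$. Changing $e_0$, we may assume that $b_1=b_2$. Subdivide $\sigma$ along $e_1+e_2$. One half splits off $e_1$ and the other splits off $e_2$, which proves the claim.

\emph{Conclusion.} If $\sigma'$ and $\sigma''$ have level $n$, then so do all the cones on the right of \eqref{product}, and their ranks are at least $r+s-1$. Let $r\geq2$ and $n={\rm lcm}(N_1,\dots,N_r)$. Then $a(N)^{n+1}$ is an integral combination of values of $a$ on cones of level $n$ and rank at least $n+2$. Hence $a(N)=0$. The second assertion is now \eqref{product} with $r=s=1$. $\Box$

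\begin{thebibliography}{BBDJS}

\bibitem[AC]{AC} N. A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. 50 (1975).

\bibitem[Ati]{Ati} M. Atiyah, \emph{On the Krull-Schmidt theorem with application to sheaves}, Bull. Soc. Math. France 84 (1956).

\bibitem[Ayo]{Ayo} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique II}, Ast\'erisque 315 (2007).

\bibitem[Bar]{Bar} A. Barvinok, \emph{Integer points in polyhedra}, EMS, 2008.

\bibitem[Beh]{Beh} K. Behrend, \emph{Donaldson-Thomas type invariants via microlocal geometry}, Ann. of Math. 170 (2009).

\bibitem[BBBJ]{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015).

\bibitem[Bit]{Bit} F. Bittner, \emph{On motivic zeta functions and the motivic nearby fiber}, Math. Z. 249 (2005).

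\bibitem[Bra]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[BBDJS]{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce, B. Szendr\H{o}i, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. 11 (2015).

\bibitem[Bri]{Bri} T. Bridgeland, \emph{An introduction to motivic Hall algebras}, Adv. Math. 229 (2012).

\bibitem[Bu]{Bu} C. Bu, \emph{A motivic integral identity for $(-1)$-shifted symplectic stacks}, preprint, 2024.

\bibitem[DM]{DM} B. Davison, S. Meinhardt, \emph{Donaldson-Thomas theory for categories of homological dimension one with potential}, arXiv:1512.08898.

\bibitem[DL]{DL} J. Denef, F. Loeser, \emph{Geometry on arc spaces of algebraic varieties}, Progr. Math. 201 (2001).

\bibitem[Des22]{Des} P. Descombes, \emph{Hyperbolic localization of the Donaldson-Thomas sheaf}, arXiv:2201.12215.

\bibitem[Des25]{Des25} P. Descombes, \emph{Hyperbolic localization in Donaldson-Thomas theory}, arXiv:2506.22400.

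\bibitem[GGM]{GGM} A. Galligo, M. Granger, Ph. Maisonobe, \emph{$\mathcal{D}$-modules et faisceaux pervers dont le support singulier est un croisement normal}, Ann. Inst. Fourier 35 (1985).

\bibitem[Gow]{Gow} R. Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[GLM]{GLM} G. Guibert, F. Loeser, M. Merle, \emph{Iterated vanishing cycles, convolution, and a motivic analogue of a conjecture of Steenbrink}, Duke Math. J. 132 (2006).

\bibitem[HK]{HK} E. Hrushovski, D. Kazhdan, \emph{The value ring of geometric motivic integration, and the Iwahori Hecke algebra of $SL_2$}, Geom. Funct. Anal. 17 (2008).

\bibitem[Joy]{Joy} D. Joyce, \emph{A classical model for derived critical loci}, J. Differential Geom. 101 (2015).

\bibitem[JS]{JS} D. Joyce, Y. Song, \emph{A theory of generalized Donaldson-Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).

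\bibitem[KL]{KL} Y.-H. Kiem, J. Li, \emph{Categorification of Donaldson-Thomas invariants via perverse sheaves}, arXiv:1212.6444.

\bibitem[KPS]{KPS} T. Kinjo, H. Park, P. Safronov, \emph{Cohomological Hall algebras for 3-Calabi-Yau categories}, arXiv:2406.12838.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Studies 166, 2007.

\bibitem[KS08]{KS08} M. Kontsevich, Y. Soibelman, \emph{Stability structures, motivic Donaldson-Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem[KS11]{KS10} M. Kontsevich, Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson-Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

\bibitem[L\^e]{Le} Q. T. L\^e, \emph{Proofs of the integral identity conjecture over algebraically closed fields}, Duke Math. J. 164 (2015).

\bibitem[MT]{MT} D. Maulik, Y. Toda, \emph{Gopakumar-Vafa invariants via vanishing cycles}, Invent. Math. 213 (2018).

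\bibitem[Mei]{Mei} S. Meinhardt, \emph{An introduction into (motivic) Donaldson-Thomas theory}, arXiv:1601.04631.

\bibitem[NP]{NP} J. Nicaise, S. Payne, \emph{A tropical motivic Fubini theorem with applications to Donaldson-Thomas theory}, Duke Math. J. 168 (2019).

\bibitem[Ric]{Ric} T. Richarz, \emph{Spaces with $\mathbb{G}_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

\bibitem[Tem]{Tem} M. Temkin, \emph{Functorial desingularization over $\Q$: boundaries and the embedded case}, Israel J. Math. 224 (2018).

\bibitem[Tha]{Tha} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\bibitem[W\l o]{Wlo} J. W\l odarczyk, \emph{Decomposition of birational toric maps in blow-ups and blow-downs}, Trans. Amer. Math. Soc. 349 (1997).

\end{thebibliography}

\end{document}
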